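\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddc}{\sqrt{-1}\,\partial\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Bounded domains with compact quotients contain\\ every finite stable homotopy type}
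\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
{\it We prove that the double suspension of any finite complex is a homotopy retract of a bounded domain in $\C^n$ which is the universal covering of a projective manifold. Arbitrary finitely generated abelian groups occur as direct summands of the higher homotopy groups of such manifolds, and their fundamental groups may have torsion. The examples are coverings of arithmetic ball quotients branched along totally geodesic divisors that cross obliquely. The analytic ingredient is an embedding theorem for infinite branched coverings of the ball.}
\end{abstract}

\section*{Introduction}

A compact complex manifold $X$ is said to be uniformized by a bounded domain $\Omega\subset\C^n$ if its universal covering is biholomorphic to $\Omega$. Koll\'ar and Pardon \cite{KP} ask which projective manifolds have a simple universal covering. Among the possible meanings of ``simple'' they list a topological one, having finite homotopy type, and an analytic one, being a bounded domain in a Stein manifold. In this paper we consider the problem of how far uniformization by a bounded domain in $\C^n$ restricts the topology of the universal covering.

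The examples in the literature are the bounded symmetric domains and the Bers domains covering Kodaira fibrations and their variants; see \cite{Gri} and the introduction of \cite{Zha}. They are contractible, and various regularity assumptions force this. If $\partial\Omega$ is of class $C^1$, all homotopy groups of $\Omega$ vanish \cite{Won,Zim}. If $\Omega$ is convex \cite{Fra} or semialgebraic \cite{OAI}, then it is symmetric.

Call $Y$ a homotopy retract of $\Omega$ if there are maps $Y\to\Omega\to Y$ whose composition is homotopic to the identity. Our first result shows that in general there is no restriction on the stable homotopy type of a finite retract.

\begin{theorem}\label{MT1}
Let $K$ be a nonempty finite simplicial complex. There is a projective manifold uniformized by a bounded domain $\Omega\subset\C^n$ such that the double suspension $\Sigma^2K$ is a homotopy retract of $\Omega$.
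\end{theorem}

\begin{remark}
(a) In particular, any stable cohomology operation which is nonzero on some finite complex is nonzero on some such domain.

\noindent (b) The dimension $n$ depends on $K$, and is always at least $3$. We make no claim about surfaces, nor about realizing all simply connected complexes without suspension.
\end{remark}

Our second result concerns the homotopy groups of $X$, including those of low degree.

\begin{theorem}\label{MT2}
1) Let $G_2,\dots,G_k$ be finitely generated abelian groups. There is a projective manifold $X$ uniformized by a bounded domain $\Omega$ such that, for $2\le j\le k$, the group $G_j$ is a direct summand of both $\pi_j(X)$ and $H_j(\Omega,\Z)$.

\noindent 2) For every $k\ge1$ there is a projective manifold uniformized by a bounded domain in $\C^{3k}$ whose fundamental group contains $(\Z/2)^k$.
\end{theorem}

Both results rest on an embedding theorem which involves no group action. Let $B\subset\PP^n$, $n\ge3$, be the ball defined by a Hermitian form $\rho$ of signature $(1,n)$. A \emph{pattern} is a family of $m\le n$ hyperplanes meeting $B$ such that
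\begin{enumerate}
\item[(i)] all principal minors of the Gram matrix of their normal vectors are nonzero;
\item[(ii)] any two of them have a common point in $B$, and no $n$ of them do.
\end{enumerate}
Fix a pattern. A family of hyperplanes is \emph{standard} if it is the image of a subfamily of the pattern under an element of $U(\rho)$. A family $\cH$ of hyperplanes meeting $B$ is \emph{$R$-sparse} if, for every closed hyperbolic ball of radius $R$, the members meeting that ball form a standard family.

\begin{theorem}\label{MT3}
For every pattern there is $R>0$ with the following property. If $\cH$ is $R$-sparse, then the universal covering of $B$ branched to order two along $\cH$ is biholomorphic to a bounded domain in $\C^n$.
\end{theorem}

Branched coverings of the ball along totally geodesic divisors go back to Mostow and Siu \cite{MS}, and the use of congruence subgroups to separate the branch locus to Gromov and Thurston \cite{GT}. The existence of the compact coverings that we need is a theorem of Stover and Toledo \cite{ST}. Our local models are Kummer coverings as in \cite{Hir}. We analyse their topology by the reflection argument of Davis \cite{Dav} and a splitting of the kind found in \cite{BBCG}.

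To prove Theorem \ref{MT3}, we build the branched covering in finite stages, each extending slightly beyond $\partial B$, and embed every stage in the preceding one. The new sheets are squeezed into a small region by an explicit map, which adapts the idea of exposing a boundary point \cite{DFW}. The resulting gluing errors are removed by $L^2$ estimates. This step plays the role of the splitting lemma of \cite{For}, with constants independent of the stage.

Notation is fixed in \S\ref{prelim}. The explicit maps are constructed in \S\ref{coll}, the stages in \S\ref{stages}, and the embeddings between them in \S\ref{emb}. The topology of the local models is studied in \S\ref{top}, and the three theorems are proved in \S\ref{pf}.

\section{Hyperplanes and Kummer coverings}\label{prelim}

Write $V=\C^{n+1}$ and $B=\{\rho>0\}$. A \emph{frame} is a system of linear coordinates $(Z_0,Z',Z_n)$ on $V$ in which $\rho=\re(Z_n\overline{Z}_0)-|Z'|^2$. Put $\zeta=Z'/Z_0$ and $\tau=Z_n/Z_0$. In a frame, we regard Hermitian forms on $\mathcal O(-1)$ as functions by evaluating them at $(1,\zeta,\tau)$. Thus $\rho=\re\tau-|\zeta|^2$.

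A frame has an origin $(0,0)\in\partial B$, a centre $o=(0,1)$, and a point at infinity $p=[0:0:1]$. A Heisenberg translation moves the origin along $\partial B$ and preserves $Z_0$. Dilating by $\lambda$ replaces $(\zeta,\tau)$ by $(\zeta/\sqrt\lambda,\tau/\lambda)$, and divides the function representing a Hermitian form by $\lambda$. Set
\[
Q(s)=\{|\tau|<s,\ |\zeta|^2<2s\},\qquad B(s,a)=\{\rho+|\tau+a|^2/s>0\}\subset\PP^n .
\]
In the ball coordinates $\mathbf z=(2\sqrt a\,\zeta,\tau-a)/(\tau+a)$ centred at $(0,a)$, we have $1-|\mathbf z|^2=4a\rho/|\tau+a|^2$. Hence $B(s,a)=\{|\mathbf z|^2<1+4a/s\}$.

Let $\omega=-\ddc\log\rho$, and normalize the hyperbolic distance by $d(o,(0,x))=|\log x|$. On $B$,
\begin{equation}\label{grad}
|\partial\log\rho|_\omega=1,\qquad \big|\partial\log|\tau+a|^2\big|_\omega\le2\quad(a\ge0).
\end{equation}
In particular $\log\rho$ and $\log|\tau|$ are $1$-Lipschitz.

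Let $H$ be a hyperplane meeting $B$, and let $x_H$ be the linear form given by a unit normal. Then $\sinh^2(d(\cdot,H)/2)=|x_H|^2/\rho$. The \emph{size} of $H$ in a frame is $a(H)=\sup_H\rho$. It is infinite exactly when $H$ is vertical, that is, when $p\in H$. Otherwise $H$ has an equation $\tau=2\langle\zeta,\zeta_H\rangle+\text{const}$, and $\rho=a(H)-|\zeta-\zeta_H|^2$ on $H$. It follows that $H\cap\overline B\subset Q(5a(H))$ if $H$ contains the origin. Moreover, if $a(H)\le1$ and $H\cap\overline B$ meets $Q(s)$, then
\begin{equation}\label{size}
\operatorname{diam}(H\cap\overline B)=O_s\big(\sqrt{a(H)}\big),\qquad d(o,H)=\log(1/a(H))+O_s(1),
\end{equation}
where the diameter is Euclidean.

\begin{lemma}\label{cpt}
Consider the standard families whose members meet $Q(s)$ and have size at least $c>0$.

\noindent 1) They lie in a compact set of standard families. In particular their members are at bounded distance from $o$.

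\noindent 2) As $c\to\infty$, they accumulate only at families of vertical hyperplanes whose equations have independent linear parts. In particular they have a common point in $B$ when $c$ is large.
\end{lemma}

\begin{proof}
A limit of such hyperplanes meets $\overline{Q(s)}$, and is either vertical or of size at least $c$. So it meets $B$, and the unit normals stay bounded. A limit family has the Gram matrix of a standard family, and is standard by Witt's theorem. The normals of vertical hyperplanes lie in $p^\perp$, where $\rho$ has kernel $p$. By (i) they are independent modulo $p$, which gives 2).
\end{proof}

Let $I$ be standard, and let $O\subset\PP^n$ be an open set on which a linear form $\ell$ has no zero. The \emph{Kummer covering} $\pi:E_I(O)\to O$ is obtained by adjoining the functions $u_H=\sqrt{x_H/\ell}$, $H\in I$. It is smooth, since the $x_H$ are linearly independent. It does not depend on $\ell$ if $O$ is simply connected. We use $\ell=Z_0$ for subsets of $Q(s)$, and $\ell=Z_n+aZ_0$ for $B(s,a)$.

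The universal branched covering in Theorem \ref{MT3} is the simply connected manifold over $B$ which, locally over $B$, is a disjoint union of components of Kummer coverings along $\cH$. It is unique by covering space theory.

\begin{lemma}\label{sc}
1) If $O$ is convex in the chart $\ell=1$ and contains a common point of $I$, then $E_I(O)$ is contractible.

\noindent 2) If $O$ is an ellipsoid meeting every member of $I$ and every intersection of two members, then $E_I(O)$ is simply connected.
\end{lemma}

\begin{proof}
For 1), lift the linear contraction to the common point.

For 2), take $\ell$ generic, so that the $x_H/\ell$ are the first members of an affine coordinate system $y$. Then $E_I(\C^n)=\C^n$, with $y_i=u_i^2$ for $i\le|I|$. Write $O=\{g<1\}$ with $g$ a positive definite quadratic function. By exhausting $O$, we may assume that $g$ is generic. The critical points of $g\circ\pi$ lie over the minima of $g$ on the flats $\{y_i=0,\ i\in\sigma\}$, $\sigma\subset\{1,\dots,|I|\}$. These minima are distinct, so $\partial g/\partial y_i\ne0$ there for $i\in\sigma$. Hence such a critical point is nondegenerate of index $|\sigma|$. Flats missing $O$ have $|\sigma|\ge3$. Thus $\C^n$ is obtained from $E_I(O)$, up to homotopy, by attaching cells of dimension at least $3$.
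\end{proof}

\section{Collapsing a cluster}\label{coll}

Fix a frame. Let $I\neq\emptyset$ and $J$ be disjoint families with standard union. Let $a_-\le a_+<\infty$ be the least and the greatest size of a member of $I$. We call $(I,J)$ a \emph{cluster} if all members of $I\cup J$ meet $Q(5a_-)$, and the members of $J$ have size at least $a_+$ and a common point in $B$.

Near $p$ we use $v=1/\tau$ and $z=\zeta/\tau$, and put $N=|v|+|z|^2$. We say that $(\tilde v,\tilde z)$ is \emph{$\eps$-close} to $(v,z)$ if
\[
|\tilde v-v|\le\eps N,\qquad |\tilde z-z|\le\eps\sqrt N .
\]
Let $\eps\le1/100$ and $s\ge10a_+$. An \emph{$(\eps,s)$-collapse} consists of an injective holomorphic map $S:E_I(B(s,a_-))\to\PP^n$ and an open set $\cR$, the \emph{root}, which $\pi$ maps biholomorphically onto $B(s,a_-)\cap\{|v|<1/s\}$. We require:
\begin{enumerate}
\item[(C1)] $S^*H=\pi^*H$ as divisors, for $H\in J$;
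\item[(C2)] $S(x)$ is $\eps$-close to $\pi(x)$ for $x\in\cR$;
\item[(C3)] $S(x)\in Q(2s)$ for $x\notin\cR$.
\end{enumerate}
On $B(s,a_-)\cap\{|v|<1/(10a_-)\}$ we have
\begin{equation}\label{cone}
\re v-|z|^2>-2/s,\qquad N\le2|v|+2/s .
\end{equation}
If in addition $|v|\ge1/s$, then $|z|^2\le3|v|$ and $N\le4|v|$. So for points of this set,
\begin{equation}\label{box}
|v|\ge1/s\quad\Longrightarrow\quad\text{every point $\eps$-close to $(v,z)$ lies in } Q(2s).
\end{equation}
It follows that an $(\eps,s)$-collapse restricts to an $(\eps,s')$-collapse for each $s'\ge s$.

\begin{proposition}\label{collapse}
For every $\eps\le 1/100$ there is $A(\eps)$ such that every cluster has an $(\eps,A(\eps)a_+)$-collapse.
\end{proposition}

\subsection{Hyperplanes of comparable size}

\begin{lemma}\label{comparable}
Proposition \ref{collapse} holds for clusters with $a_+\le Da_-$, with a constant depending also on $D$.
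\end{lemma}

\begin{proof}
Dilate so that $a_-=1$. By Lemma \ref{cpt}, the clusters lie in a compact set of pairs $(I,J)$ for which $J$ has a common point in $B$ and no member of $I$ contains $p$. We treat one such pair. The choices below work uniformly for nearby pairs, so this suffices.

\smallskip\noindent\emph{Coordinates.}
The span of the $x_H$, $H\in J$, is definite and has dimension less than $n$. So it does not contain the isotropic form $Z_0$. Choose a generic linear form $\ell$ without zeros on $\overline B$, with $\ell/Z_n=1$ at $p$. Then $\ell$ is independent of the $x_H$, $H\in I\cup J$, and $Z_0$ is not in the span of $\ell$ and the $x_H$, $H\in J$.

Put $k=n-|J|$. Choose affine coordinates $y$ on the chart $\ell=1$ such that $y_{k+1},\dots,y_n$ define $J$, while $|I|$ of $y_1,\dots,y_k$ define $I$ and the others have no zero on $\overline B$. Normalize $y_i(p)=1$ for $i\le k$. Write $y_i=u_i^2$ for $i\le k$ and $y_i=u_i$ for $i>k$. Let $\cK\subset\C^n$ be the preimage of $\overline B$, and let $u^0$ be the point over $p$ with $u^0_1=\dots=u^0_k=1$. For large $s$, we identify $E_I(B(s,1))$ with an open set which contains $u^0$ and lies in an arbitrarily small neighbourhood of $\cK$.

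The function $v_0=Z_0/\ell$ has the form
\[
v_0=\sum_{i\le k}c_i(u_i^2-1)+\sum_{i>k}c_i(u_i-u_i^0).
\]
By the choice of $\ell$, we may assume $c_1\ne0$. The real hyperplane $\re v_0=0$ is tangent to the ellipsoid $B$ at $p$, so $\re v_0\ge c|y-y(p)|^2$ on $\overline B$. For small $\delta>0$, the function $T=v_0+\delta\sum_{i\le k}(1-u_i)^4$ therefore satisfies
\[
\re T\ge c|u-u^0|^2\quad\text{on }\cK .
\]
Let $\psi$ be the linear part of $v_0$ at $u^0$. Then $|\psi|\le C|T|$ on $\cK$.

Choose $\beta\in\C$ with $\re(c_1\beta)<0$ and $\re(c_1\beta^2)<0$. Along the ray $u^0+x\beta e_1$, $x>0$, we have $\re v_0<0$. So this ray misses $\cK$. For $b$ large and $\mu$ small, put $\sigma=e^{-b/\mu}$ and
\[
G(u)=u-\mu\beta\log(T+\sigma)\,e_1 .
\]
We define $G$ on the set of points within distance $\mu$ of $\cK$ at which $\re T>-\sigma/2$.

\smallskip\noindent\emph{For fixed $b$ and small $\mu$, the map $G$ is injective.}
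Near $u^0$, use a small polydisc in the coordinates $(T,u_2,\dots,u_n)$. There
\[
\frac{\partial}{\partial T}\Big(-\frac{G_1}{\beta}\Big)=-\frac1\beta\frac{\partial u_1}{\partial T}+\frac{\mu}{T+\sigma}
\]
has positive real part, because $\partial u_1/\partial T$ is close to $1/(2c_1)$. A function on a convex planar set whose derivative has positive real part is injective (Noshiro--Warschawski). So $G$ is injective on the part of its domain in this polydisc, which is independent of $\mu$.

Suppose now that $G(u)=G(u')$ with $u\ne u'$ along a sequence $\mu\to0$, and pass to limits in $\cK$. The limits are not both $u^0$. Nor are both different from $u^0$, since $G\to\id$ away from $u^0$, together with its derivatives. If exactly one limit is $u^0$, the other lies on the ray, since $-\mu\log(T+\sigma)$ accumulates only in $[0,b]$. This is a contradiction.

\smallskip\noindent\emph{The collapse.}
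Put $\gamma=-2c_1\beta$, $\kappa=\mu\gamma/\sigma$ and
\[
\tilde v_0=\frac{\psi+\mu\gamma\log(1+T/\sigma)}{1+\kappa}.
\]
In the affine coordinates $(v_0,y_2,\dots,y_n)$, define
\[
S(u)=(\tilde v_0,\ 2u_2-1,\dots,2u_k-1,\ u_{k+1},\dots,u_n).
\]
This is $G$ followed by an invertible affine map. So $S$ is injective, and it satisfies (C1).

For $\re x\ge0$ we have $|\log(1+x)|\ge c\log(1+|x|)$. By concavity of the logarithm, $|\mu\gamma\log(1+T/\sigma)|\ge c'b|T|$ on $\cK$. Fix $b$ with $c'b>C$. Then $\tilde v_0\ne0$ on $\cK\setminus\{u^0\}$.

Near $u^0$ we have $|u-u^0|^2=O(N)$, $\psi=v_0+O(N)$ and $T=v_0+O(N^2)$. Thus
\[
\tilde v_0-v_0=\frac{O(N)}{1+\kappa}+O_\mu(N^2),\qquad y_i\circ S-y_i=O(N)\quad(i\ge2).
\]
Also $v/v_0$ is holomorphic and equal to $1$ at $p$, and $|\kappa|\to\infty$ as $\mu\to0$. So for a fixed small $\mu$, the map $S$ is $\eps$-close to $\pi$ on a neighbourhood $O$ of $u^0$. For large $s$, take as root the part of $O$ over $B(s,1)\cap\{|v|<1/s\}$; this is a full sheet by \eqref{cone}. Then (C2) holds. Condition (C3) holds in $O$ by \eqref{box}. It holds outside $O$ for large $s$, because $S$ maps a neighbourhood of $\cK\setminus O$ into a compact subset of $\{Z_0\ne0\}$.
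\end{proof}

\subsection{Hyperplanes of arbitrary size}

\begin{proof}[Proof of Proposition \ref{collapse}]
We use induction on $j=|I|$. The case $j=1$ is Lemma \ref{comparable}. Let $A'(\eps)$ work for fewer than $j$ hyperplanes, and dilate so that $a_+=1$.

Put $D_1=1$. Given $D_i$, choose $s_i\ge10$ such that clusters with $a_+=1$ and $a_-\ge1/D_i$ have $(\eps/4,s_i)$-collapses. Put $\eps_i=\min(\eps/4,1/(16D_is_i))$. Choose $D_{i+1}>D_i$ so large that Lemma \ref{cpt} gives a common point for $s=5$, $c=D_{i+1}/D_i$, and that $s_i'=A'(\eps_i)/D_{i+1}$ satisfies
\[
s_i'<1,\qquad Q(2s_i')\subset B(s_i,a)\quad\text{for }1/D_i\le a\le1 .
\]
For some $i\le j$, no member of $I$ has size in $[1/D_{i+1},1/D_i)$. Split $I=I'\cup I''$ into the members below and above this gap. If $I'$ is empty we are done. Otherwise $(I',I''\cup J)$ has an $(\eps_i,s_i')$-collapse $(S',\cR')$, and $(I'',J)$ has an $(\eps/4,s_i)$-collapse $(S'',\cR'')$. Let $a$ be the least size in $I''$, and put $s=12s_i$.

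We claim that $S'$ maps $E_{I'}(B(s,a_-))$ into $B(s_i,a)$. Off $\cR'$ this follows from (C3). For a point of $\cR'$ over $(v,z)$ with image $(\tilde v,\tilde z)$, (C2) and \eqref{cone} give
\[
\re\tilde v-|\tilde z|^2>-\frac2s-4\eps_iN\ge-\frac3s-8\eps_i|v|,\qquad |1+a\tilde v|\ge\tfrac12(1+a|v|).
\]
Hence $|1+a\tilde v|^2/s_i\ge3/s+8\eps_i|v|$, which proves the claim.

By (C1) and Lemma \ref{sc}, $S'$ lifts to an injective map $\widehat S':E_I(B(s,a_-))\to E_{I''}(B(s_i,a))$. The lift is bijective on the fibres of the coverings along $I''$. Put $S=S''\circ\widehat S'$. Let $\cR$ consist of the points over $\cR'\cap\{|v|<1/s\}$ which $\widehat S'$ maps into $\cR''$. Since $|v|<1/s$ implies $|\tilde v|<1/s_i$, this is a single sheet.

If $\widehat S'(x)\notin\cR''$, then $S(x)\in Q(2s_i)$. If $\widehat S'(x)\in\cR''$, then $x$ lies over $\cR'$, and $S(x)$ is $\eps$-close to $\pi(x)$. In this case either $x\in\cR$ or \eqref{box} applies. So $S$ is an $(\eps,s)$-collapse, and we may take $A(\eps)\ge12\max_{i\le j}s_i$.
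\end{proof}

\section{Construction of the stages}\label{stages}

Put $L=e^{25}$. We shall choose constants $L',\eta,\eps,\Lambda,a_0$ in this order. The constants $L'$ and $\Lambda$ are large and the others small, each in terms of the pattern and the earlier ones. In particular $a_0\le\Lambda^{-2}$ and $A(\eps)a_0\le1/100$. Implied constants do not depend on $\eps,\Lambda,a_0$ or the stage. Put
\[
R_j=4^j\log(1/a_0),\qquad R=R_{n+2},
\]
and fix an $R$-sparse family $\cH$. In a given frame, a member of $\cH$ is \emph{large} if its size is at least $1/\eta$, and \emph{small} if its size is at most $a_0$.

\subsection{Stages and their charts}

A \emph{stage} is a complex $n$-manifold $W$ with a holomorphic map $\pi:W\to\PP^n$ and a smooth Hermitian metric $t$ on $\pi^*\mathcal O(-1)$. We require that $r=\rho/t$ satisfies $r>-2$, that $\{r\ge c\}$ is compact for $c>-2$, and that the following hold.
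\begin{enumerate}
\item[(S1)] $M=\{r>0\}$ is simply connected. On $\{r\ge L\}$, off the ramification locus, $-\ddc\log r\ge\frac12\pi^*\omega$ and $|\partial\log r|_{\pi^*\omega}\le10$.
\item[(S2)] Let $r(w)\ge L$, and let $O$ be the hyperbolic unit ball about $\pi(w)$. The component of $\pi^{-1}(O)$ containing $w$ is a component of the Kummer covering along all members of $\cH$ meeting $O$.
\item[(S3)] Every $w$ with $r(w)\le L$ has a \emph{chart}. This consists of a frame with $\pi(w)=(0,\tau)$, $\tau\in[-3,2L]$, and a function $t_0$ on $Q(L')$ with $\|\log t_0\|_{C^2}\le\eta$. Every member of $\cH$ meeting $Q(L')\cap\overline B$ is large or small. The component $U$ of $\pi^{-1}(Q(L'))$ containing $w$ is a component of $E_J(Q(L')\cap\{\rho>-2t_0\})$, where $J$ consists of the large members meeting $Q(L')$. Finally, $t=\pi^*t_0$ on $U$.
\end{enumerate}
By Lemma \ref{cpt}, $J$ is standard and nearly vertical. In a chart, $r$ is $C^2$-close to $\re\tau-|\zeta|^2$. So for small $\eta$, the inequalities of (S1) hold on all of $M$. Also $r$ has no critical point in $\{0<r\le L\}$, because every flat of $J$ has a tangent vector close to $\partial/\partial\tau$. Hence
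\begin{equation}\label{deep}
\{r>L\}\ \text{is simply connected.}
\end{equation}

\begin{lemma}\label{compare}
Let a point lie in $Q(s)$ for two frames. Suppose that a Hermitian metric $t$ satisfies $|\log t|+|d\log t|\le\eta'$ at this point in both frames, with $\eta'$ small in terms of $s$. Then the transition matrix is bounded in terms of $s$. The two forms $Z_0$ agree up to a factor of modulus one and an error $O_s(\eta')$.
\end{lemma}

\begin{proof}
Represent the point by $Z\in V$ with $t(Z)=1$. In either frame $Z$ is bounded, and the linear form $\partial t|_Z$ is within $O_s(\eta')$ of a unimodular multiple of $Z_0$. This gives the last assertion. The vector $Y$ dual to $\partial t|_Z$ is bounded, with $\langle Z,Y\rangle=1$ and $\rho(Y)=O_s(\eta')$. So $Z+(4s+1)Y$ is bounded in both frames and has $\rho\ge1$. As $U(\rho)$ acts properly on $B$, the transition is bounded.
\end{proof}

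We choose $L'$ so large that $Q(L')$ contains the set $Q(3L)$ of any frame related to the given one as in Lemma \ref{compare}, with $s=3L$ and $\eta'$ small. We also require that it contains the hyperbolic unit balls about $(0,\tau)$ for $0<\tau\le2L$.

\subsection{The next stage}

Fix a chart for every $w$ with $r(w)\le L$. Call $w$ \emph{critical} if some $H\in\cH$ of size in $[a_0\Lambda^{-2},a_0]$ meets $Q(1)\cap\overline B$. Then $d(o,H)\le R_1$ by \eqref{size}. At most $n$ members lie within distance $R$ of $o$. So for some $1\le j\le n$, no member has distance from $o$ in $(R_j,4R_j]$.

Every member within distance $R_j$ of $o$ meets $H$ in $B$, and is therefore large or small. The large ones form $J$. Let $I$ consist of the small ones. Translate the origin to a point of $\partial B$ on the smallest member of $I$. All other members of $I\cup J$ meet this one in $B$, so $(I,J)$ is a cluster. The part of $U$ over the translated $Q(L)$ is the connected manifold $E_J(Q(L)\cap\{\rho>-2t_0\})$. We call it the \emph{site} of $w$.

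Choose a maximal family of disjoint sites; it is finite by compactness. For each chosen site, take an $(\eps,s)$-collapse $(S,\cR)$ of its cluster with $s=1/100$.

Fix a smooth concave function $\theta$ with $\theta'=1$ on $(-\infty,5]$, $\theta=0$ on $[40,\infty)$ and $|\theta''|\le1/16$. Let $\chi$ be a cut-off function of $|\tau|$ which is $0$ for $|\tau|\le9$ and $1$ for $|\tau|\ge10$. Put $t'=t/\Lambda$ outside the chosen sites, and on them put
\[
t'=\Lambda^{-1}\,t_0^{\chi}\,\exp\theta\big(\log|\tau+a_-|^2\big).
\]
The two definitions agree for $|\tau|\ge L/2$. For $|\tau|\le9$ we have $t'=c_\theta|\tau+a_-|^2/\Lambda$ with a constant $0<c_\theta\le1$. We use this last formula to define $t'$ on the \emph{bubble}
\[
E_{I\cup J}(B'),\qquad B'=B(\Lambda/(2c_\theta),a_-).
\]
Put $r'=\rho/t'$; thus $B'$ is the set where $r'>-2$. The preimage of $\cR$ in the bubble is again called the root.

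To form $W'$, start from $\{r'>-2\}\subset W$ and delete the set $\{|\tau|\le s\}$ from each chosen site. Delete from each bubble the part of the root where $|\tau|\ge9$. Then glue along $\{s<|\tau|<9\}$. There both pieces are Kummer coverings of the same set along $J$. They are identified by the principal branch of $\sqrt{\tau+a_-}$, which exists since $\Lambda$ is large. The \emph{inner part} of a bubble is the complement of the part of the root where $|\tau|\ge8$. Note that
\begin{equation}\label{frozen}
\{r>L\}\ \text{is an open subset of } W',\ \text{and } r'=\Lambda r \text{ on it.}
\end{equation}

\begin{proposition}\label{next}
$(W',\pi,t')$ is a stage.
\end{proposition}

\begin{proof}
The sets $\{r'\ge c\}$ are compact by construction.

\smallskip\noindent\emph{Condition (S1).}
Outside the sites the inequalities are inherited from $M$. On sites and bubbles they follow from \eqref{grad}, since $0\le\theta'\le1$, $|\theta''|\le1/16$ and $\eta$ is small.

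In a site, consider the slab $B\cap\{\frac13<\re\frac1{\tau+1}<\frac12\}$. It lies in $\{s<|\tau|<2\}$ and is convex in ball coordinates centred at $o$. By Lemma \ref{cpt}, it contains a common point of $J$ near $(0,3/2)$. So its preimage in the site is contractible. This preimage separates $M$, and it also separates $E_{I\cup J}(B)$. Both of these spaces are simply connected, so by van Kampen's theorem all the pieces are simply connected. The set $\{r'>0\}$ is assembled from such pieces along the same slabs, and is therefore simply connected.

\smallskip\noindent\emph{Points of an inner part.}
Put $q=(0,a_-)$ and $\delta=c_\theta a_-/\Lambda$. In ball coordinates centred at $q$, we have $r'=(1-|\mathbf z|^2)/(4\delta)$. By \eqref{size}, points within distance $\log(1/\delta)$ of $q$ lie within $2R_j+\log\Lambda+O(1)\le3R_j$ of the centre of the old chart. So they have distance at least $R_1$ from every member outside $I\cup J$. This gives (S2). Indeed, the neighbourhood in question meets the root only where $|\tau|<L$, and there the bubble and $W'$ agree over $B$.

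Suppose $r'(w)\le L$. Dilate by $a_-$, rotate about $q$ to bring $\pi(w)$ to the real $\tau$-axis near the origin, and dilate by $\delta$. In the new frame, $t'=|1+\delta\tau|^2$ and $q=(0,1/\delta)$. The members of $I\cup J$ pass within bounded distance of $q$ by Lemma \ref{cpt}, so they are large. All other members have distance at least $R_1$ from the new centre. Those meeting $Q(L')\cap\overline B$ are therefore small, and none meeting $Q(L')$ is large.

It remains to see that the component over the new $Q(L')$ containing $w$ does not reach the part of the root where $|\tau|=17/2$ in the frame of the site. Suppose it did. At such a point, a translation and a dilation of order $1/\Lambda$ of the frame of the site make $\log t'$ of size $O(\Lambda^{-1/2})$ in $C^1$. By Lemma \ref{compare}, the new $Q(L')$ has diameter $O(\Lambda^{-1/2})$ in the frame of the site. The component would then miss the inner part, which is absurd. This proves (S3).

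\smallskip\noindent\emph{Other points.}
Such a point $w$ belongs to $W$. Suppose $r'(w)\ge L$. Then $w$ has in $W$ the neighbourhood required by (S2). If $r(w)\ge L$, this is (S2) for $W$. Otherwise it follows from (S3), since $\rho\ge c/\Lambda>a_0$ on the unit ball. This neighbourhood misses the deleted sets because $\log|\tau|$ is $1$-Lipschitz.

Suppose $r'(w)\le L$. In its old chart, $\pi(w)$ is within $O(1/\Lambda)$ of the origin. By Lemma \ref{compare}, $\log(\Lambda t')$ is given near $w$ by a function bounded in $C^2$ on a Euclidean ball of fixed radius. Dilate by $t'(0,0)$, which is of order $1/\Lambda$. Then $\|\log t'\|_{C^2}=O(\Lambda^{-1/2})$ on the new $Q(L')$.

Let $H\in\cH$ meet the new $Q(L')\cap\overline B$, or be large and meet the new $Q(L')$. Then $H\cap\overline B$ passes within $O(\Lambda^{-1/2})$ of the origin of the old chart. So $H$ was large or small there. If it was large, it remains so. If its old size was less than $a_0\Lambda^{-2}$, it remains small.

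In the remaining case $w$ is critical. The origin of its site is within $O(\Lambda^{-1/2})$ of $\pi(w)$, so the site contains $w$. By maximality this site meets a chosen site. By Lemma \ref{compare} and connectedness, it lies in the set $U$ of the corresponding chart, and the two frames are boundedly related. Hence $H$ meets in $B$ the smallest member of the chosen cluster. By \eqref{size}, $w$ lies in the chosen site and has $|\tau|<1$ there. This contradicts the assumption on $w$, and (S3) follows.
\end{proof}

\section{Embedding of consecutive stages}\label{emb}

\begin{proposition}\label{embed}
If $\eps$ is small enough, there is an injective holomorphic map $\iota:W'\to W$. It moves each point $w$ with $r(w)>L$ by at most $C\eps/r(w)$ in the metric $\pi^*\omega$.
\end{proposition}

We use the following form of H\"ormander's theorem \cite[Chapter VIII, Theorem 6.1]{Dem}. Let $(Y,\varpi)$ be a Stein K\"ahler manifold, and let $F$ be a Hermitian holomorphic vector bundle with curvature at least $\varpi\otimes\id$ in the sense of Nakano. Then every square integrable $\dbar$-closed $F$-valued $(n,1)$-form $f$ equals $\dbar\xi$ for some $\xi$ with $\int|\xi|^2\le\int|f|^2$.

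\begin{proof}[Proof of Proposition \ref{embed}]
\emph{Step 1. A deformation of $W$.}
In a chosen site, use the root to regard $S$ as a map on $\{3<|\tau|<8,\ |\zeta|^2<16\}$. There $S-\id=O(\eps)$. For $H\in J$ put $y_H=x_H/Z_0$. By (C1) and Cauchy's estimates, $y_H\circ S=y_H(1+g_H)$, where $g_H$ and its derivatives are $O(\eps)$ on compact subsets.

Let $\chi_1$ be a cut-off function of $|\tau|$ which is $0$ for $|\tau|\le4$ and $1$ for $|\tau|\ge5$. Then $\Theta=\id+\chi_1(S-\id)$ is $O(\eps)$-close to the identity in $C^2$. It lifts to the Kummer covering by $u_H\mapsto u_H\sqrt{1+\chi_1g_H}$. Call the lift $\widehat\Theta$. On the part $\{|\tau|<7\}$ of each chosen site, replace the complex structure by its pullback under $\widehat\Theta$. Nothing changes for $|\tau|>5$. We obtain a complex manifold $W^\flat$ with the same underlying smooth manifold as $W$.

\smallskip\noindent\emph{Step 2. $W'$ embeds in $W^\flat\cap\{r>-1/2\}$.}
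Let $D$ be $E_I(B')$ with the part of the root where $|\tau|\ge6$ removed. For $H\in J$, the function
\[
f_H=\frac{y_H\circ S}{x_H/(Z_n+a_-Z_0)}
\]
is holomorphic and nowhere zero on $D$. On the part $\{5<|\tau|<6\}$ of the root, it has the square root $\sqrt{\tau+a_-}\sqrt{1+g_H}$. So the double covering of $D$ defined by $\sqrt{f_H}$ extends trivially over the rest of the root. Since $E_I(B')$ is simply connected, this square root extends to $D$.

Thus $S$ lifts to an injective holomorphic map $\widehat S$ on the part of the bubble over $D$. It agrees with $\widehat\Theta$ on $\{5<|\tau|<6\}$. By (C2) and (C3), $S(D)\subset\{\rho>-1/4,\ |\tau|<13/2\}$. Define $\jmath=\widehat\Theta^{-1}\circ\widehat S$ over $D$, and $\jmath=\id$ on the rest of $W'$. This is a holomorphic map into $W^\flat\cap\{r>-1/2\}$. The points which it does not fix are sent into $\{|\tau|<11/2\}$, so it is injective.

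It remains to embed $W^\flat\cap\{r>-1/2\}$ in $W$.

\smallskip\noindent\emph{Step 3. Uniform local geometry.}
To each $w$ with $r(w)\ge-3/2$ attach a frame: that of its chart if $r(w)\le L$, and one with centre $\pi(w)$ otherwise. Let $O_w(c)$ be the component containing $w$ of the preimage of the Euclidean ball of radius $c$ about $\pi(w)$.

For a small fixed $c_0$, the set $O_w(c_0)$ is a component of a Kummer covering along hyperplanes meeting that ball. By Lemma \ref{cpt}, their equations extend to affine coordinates $y$ with bounded matrix and inverse. Taking square roots of these equations gives coordinates $u$ on $O_w(c_0)$. If two such sets meet, their frames are boundedly related. For two charts this is Lemma \ref{compare}. In the other cases a common point lies in a fixed compact subset of $B$ in both frames. On the sets which meet a region $\{|\tau|\le5\}$ of a chosen site, we compose $\pi$ and $y$ with $\Theta$, and $u$ with $\widehat\Theta$, so that they become holomorphic on $W^\flat$.

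Fix $c_2\ll c_1\ll c_0$, and choose a maximal set of points $w$ for which the $O_w(c_2)$ are disjoint. The sets $O_w(c_1/2)$ then cover $\{r\ge-3/2\}$. By comparison of volumes, each $O_w(c_1)$ meets a bounded number of the others. Take a partition of unity $\chi_w$ subordinate to the $O_w(c_1)$, whose members are locally functions of $y$ bounded in $C^2$.

Put $\varphi=-\log(r+3)$ and $\varpi=\ddc\varphi$. Then
\begin{equation}\label{psh}
\varpi\ge c\,\ddc|y|^2\quad\text{on each }O_w(c_0).
\end{equation}
In a chart this holds because $-\log(\re\tau-|\zeta|^2+3)$ is strictly plurisubharmonic and $\eta,\eps$ are small. Elsewhere $r\ge Le^{-10}$, and it follows from (S1) and the identity
\[
\varpi=\frac{r}{r+3}\Big(-\ddc\log r-\frac{3}{r+3}\sqrt{-1}\,\partial\log r\wedge\dbar\log r\Big).
\]
The oscillation of $\varphi$ on each $O_w(c_0)$ is bounded.

The Levi form of $\sum_w\chi_w|u|^2$ is positive on the kernel of $dy$. So adding a small multiple of this function to $\varphi$ gives a strictly plurisubharmonic function near $\{r\ge-3/2\}$. As $W^\flat\cap\{r>-3/2\}$ is a relatively compact sublevel set of $\varphi$, it is Stein. Let $Y$ be the complement in it of the ramification divisor. Then $Y$ is Stein, and $\varpi$ is a K\"ahler form on $Y$.

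\smallskip\noindent\emph{Step 4. A Cousin problem.}
Make $\pi^*\mathcal O(1)$ into a holomorphic line bundle $\cL$ on $W^\flat$ by declaring $Z_0$ holomorphic on each region $\{|\tau|<7\}$. The tautological section $Z^{\rm out}$ of $V\otimes\cL$ is holomorphic outside the regions $\{|\tau|\le5\}$. The section $Z^{\rm in}=Z_0\cdot(1,\Theta)$ is holomorphic on $\{|\tau|<7\}$. Write $Z$ for either of them.

Let $\cE\subset V\otimes\cL$ be the sheaf of sections $\xi$ such that $x_H(\xi)$ is divisible by $x_H(Z)$ wherever $\pi$ is ramified over $H$. It is locally free. Indeed, let $e_0,\dots,e_n$ be dual to $Z_0,Z_0y_1,\dots,Z_0y_n$. A local basis consists of $y_iZ_0e_i$ for the ramified coordinates and $Z_0e_i$ for the other indices.

Tensor these bases with $\partial_{u_1}\wedge\dots\wedge\partial_{u_n}$, declare them orthonormal, and patch the metrics by the $\chi_w$. This gives a metric on $F=\cE\otimes K_{W^\flat}^{-1}$. Its local matrices are functions of $y$, bounded in $C^2$ and with bounded inverse. Here we use that a hyperplane which is ramified in only one of two overlapping coordinate sets stays at a definite distance from the overlap of the supports. By \eqref{psh}, the curvature of $F$ is bounded by $C\varpi$.

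On $\{5<|\tau|<7\}$, the difference $Z^{\rm in}-Z^{\rm out}$ is a section of $\cE$ of size $O(\eps)$. Interpolate between the two sections on $\{11/2\le|\tau|\le13/2\}$ by a cut-off function of $|\tau|$. We obtain a smooth section $Z^*$ with $\dbar Z^*=\sum_ef_e$. Here $e$ runs over the chosen sites, and $f_e$ is a $\dbar$-closed $F$-valued $(n,1)$-form supported in the site $e$, with $\int_Y|f_e|^2\le C\eps^2$.

Let $\operatorname{dist}$ be the distance in the intersection graph of the sets $O_w(c_1)$. Choose a vertex $w_e$ whose set meets the support of $f_e$, and put $d_e=\sum_w\chi_w\operatorname{dist}(w,w_e)$. Then $d_e$ is bounded on the support of $f_e$, and $\pm\ddc d_e\le C\varpi$. The graph has bounded degree, so we can fix $\lambda$ with $\sum_ee^{-\lambda d_e}\le C$ everywhere. Next fix $\alpha\ge1$ such that the metric of $F$, multiplied by $e^{-2\alpha\varphi+2\lambda d_e}$, has curvature at least $\varpi\otimes\id$. H\"ormander's theorem gives $\xi_e$ with
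\[
\dbar\xi_e=f_e,\qquad \int_Y|\xi_e|^2e^{-2\alpha\varphi+2\lambda d_e}\le C\eps^2 .
\]
The integral of an $(n,0)$-form does not involve $\varpi$. So the coefficients of $\xi_e$ are square integrable in the coordinates $u$. Locally $\xi_e$ differs by a holomorphic section from $0$ or from a cut-off multiple of $Z^{\rm in}-Z^{\rm out}$. Hence it extends across the ramification divisor. The mean value inequality gives $|\xi_e|\le C\eps e^{\alpha\varphi-\lambda d_e}$ on $\{r\ge-5/4\}$. There $\xi=\sum_e\xi_e$ satisfies
\[
|\xi|\le\frac{C\eps}{r+3}.
\]

\smallskip\noindent\emph{Step 5. The embedding.}
The section $\widetilde Z=Z^*-\xi$ is holomorphic, and locally differs from $Z$ by a section of $\cE$ of size $O(\eps)$. So the map $[\widetilde Z]$ multiplies each ramified coordinate $y_i$ by a function $1+O(\eps)$, and changes the others by $O(\eps)$. Taking principal square roots, we obtain local lifts of $[\widetilde Z]$ to $W$. They agree on overlaps, since each is obtained by lifting the segment from the tautological section to $\widetilde Z$. They define a holomorphic map $\Psi:W^\flat\cap\{r>-1\}\to W$.

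By Cauchy's estimates, $\Psi$ is $O(\eps)$-close to the identity in $C^1$ in the coordinates $u$. Two points of $\{r>-1/2\}$ with the same image thus lie in one coordinate ball, and coincide if $\eps$ is small. All the constants are independent of $\eps,\Lambda,a_0$ and the stage, so $\eps$ can be fixed once and for all. Put $\iota=\Psi\circ\jmath$. On $\{r>L\}$ we have $\jmath=\id$ and $Z^*=Z^{\rm out}$, so the estimate follows from the bound on $\xi$.
\end{proof}

\section{Topology of Kummer coverings}\label{top}

From now on $\rho=\sqrt2\,|z_0|^2-|z_1|^2-\dots-|z_n|^2$, and we identify $B$ with the unit ball in the evident way. We call a pattern \emph{rational} if it is defined over $\Q(\sqrt2)$. Hyperplanes defined over this field are dense among the real hyperplanes. Write $E(O)$ for the Kummer covering along the whole pattern.

\begin{proposition}\label{model}
1) For every nonempty finite complex $K$, there is a rational pattern such that $\Sigma^2K$ is a homotopy retract of $E(B)$.

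\noindent 2) If $G$ is cyclic of infinite or prime power order, there is a rational pattern such that $G$ is a direct summand of $H_2(E(B),\Z)$.
\end{proposition}

\begin{proof}
Let a pattern be given by real affine functions $y_i=u_i^2$. Let $P$ be the chamber $\{y_i\ge0\ \text{for all } i\}$ in the real ball, and let $\partial P$ be the union of its facets $P\cap\{y_i=0\}$. Define a continuous map
\[
c_P:E(B)\to P/\partial P
\]
as follows. A point over $\mathbf z$ goes to $\re\mathbf z$ if every $u_i$ lies in the closed sector $|\arg u_i|\le\pi/4$, and to the base point otherwise. The preimage $E_P$ of $P$ is the union of the reflected copies of $P$, and $c_P$ collapses all copies but one. The spaces involved are semialgebraic, and we triangulate them compatibly.

\smallskip
1) Embed $K$ in a sphere $S^{d-1}$ as a neighbourhood retract. Cover it by finitely many open caps $\{\lambda_i<0\}$, $1\le i\le k$, contained in that neighbourhood. Here the $\lambda_i$ are affine functions on $\R^d$ with $\lambda_i(0)>0$. The part of the boundary of the polyhedron $\{\lambda_i\ge0\}$ inside the open unit ball projects radially onto the union of the caps, homeomorphically. So $K$ is a homotopy retract of the nerve $\cN$ of the facets in the open ball. After a slight rescaling, every face meeting the closed ball meets the open ball. We discard the $\lambda_i$ whose facets miss the ball.

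On $\R^n=\R^d\times\R\times\R^k$, with coordinates $(x,h,w)$, put
\[
y_0=h,\qquad y_i=\lambda_i(x)-2\lambda_i(0)h+\delta w_i\quad(1\le i\le k).
\]
The facets $1,\dots,k$ of $P$ contain the point $(0,\frac12,0)$. For small $\delta>0$, a nonempty set of them has a common point with the facet $0$ exactly when it is a simplex of $\cN$. The $y_i$ have independent linear parts, so these incidences persist under small perturbations. We perturb to obtain a rational pattern. The nerve of the facets of $P$ is the union of a simplex and a cone, meeting along $\cN$. Hence $\partial P\simeq\Sigma\cN$ and $P/\partial P\simeq\Sigma^2\cN$. It suffices to find a homotopy section of $c_P|_{E_P}$.

The halves $\{\pm u_0\ge0\}$ of $E_P$ are contractible, as one sees by contracting $P$ to a common point of the facets $1,\dots,k$. Their intersection is connected, because each facet meets the facet $0$. So $E_P$ has the homotopy type of a simply connected suspension.

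The map $c_P|_{E_P}$ is obtained by collapsing the subspaces $\{u_i\le0\}$ one after another. Each of them is a retract, by $u_i\mapsto-|u_i|$. Now let $Y$ be a simply connected co-H-space, and let the subcomplex $Y'$ be a retract. The map
\[
Y\to Y\vee Y\to Y'\vee(Y/Y')
\]
is a homology isomorphism of simply connected complexes, and so is a homotopy equivalence. Hence $Y\to Y/Y'$ has a homotopy section, and $Y/Y'$ is again a simply connected co-H-space. Applying this $k+1$ times proves 1).

\smallskip
2) Take a connected flag complex $K$ of dimension at most $2$, with $m\ge4$ vertices and $H_1(K)=G$. Consider the symmetric matrix with diagonal entries $1$, entries $-\frac12+\delta$ for the edges of $K$, and entries $-\frac12-3\delta$ for the other pairs. For small $\delta>0$ it has signature $(m-1,1)$ and nonzero principal minors. Its positive definite principal submatrices are those of order at most $2$, and those of order $3$ given by triangles of $K$. It is the Gram matrix, for $-\rho$, of a real pattern with $n=m$. Perturb this pattern to a rational one.

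The union of the real hyperplanes in the real ball is homotopy equivalent to its nerve, which is $K$ with all missing edges added. So $G$ is a direct summand of its first homology group. That group equals $\bigoplus_P H_2(P/\partial P)$, where $P$ runs over all chambers. As $G$ is indecomposable, it is a direct summand of one term. Changing the signs of the $y_i$, we may assume that this term belongs to the chamber considered above. The alternating sum of the reflected copies of a relative cycle in $(P,\partial P)$ is a cycle in $E_P$. This gives a right inverse of $c_P$ on homology, and proves 2).
\end{proof}

\section{Proof of Main Theorems}\label{pf}

\subsubsection*{Proof of Theorem \ref{MT3}}
\begin{proof}
We first find a point $q$ at distance at least $R_2$ from all members of $\cH$. In any ball coordinates, at most $n$ members lie within distance $R$ of $0$. Their normalized equations are affine functions with gradient of length at least $1$. So at some point of the hyperbolic sphere of radius $R/2$, all of them have modulus at least $c(n)>0$. That point has distance at least $R/2-O(1)$ from every member of $\cH$.

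In ball coordinates centred at $q$, put $W_0=\{|\mathbf z|^2<1+8a_0\}$ and $r_0=(1-|\mathbf z|^2)/(4a_0)$. This is a stage, by the argument used for the inner parts in Proposition \ref{next}. Propositions \ref{next} and \ref{embed} now give stages $W_k$ and injective holomorphic maps $\iota_k:W_{k+1}\to W_k$.

By \eqref{frozen}, the manifolds $\{r_k>L\}$ form an increasing sequence. Their union $\Omega$ is simply connected by \eqref{deep}. At each of its points $r_k\to\infty$, so the neighbourhood given by (S2) lies in $\Omega$ for large $k$. Since the radius in (S2) is fixed, $\Omega\to B$ is the universal covering branched along $\cH$.

The maps $\Phi_k=\iota_0\circ\dots\circ\iota_{k-1}$ are injective, with values in the bounded set $W_0\subset\C^n$. A subsequence converges locally uniformly to a bounded holomorphic map $\Phi:\Omega\to\C^n$. On the ball $\{|\mathbf z|<1/2\}\subset W_0$, the map $\iota_k$ moves points by at most $Ca_0\Lambda^{-k}$. So $\Phi$ is within $Ca_0$ of the identity on $\{|\mathbf z|<1/4\}$, and its Jacobian is not identically zero. By Hurwitz's theorem, $\Phi$ is injective.
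\end{proof}

The next proposition provides the compact quotients.

\begin{proposition}\label{compact}
Fix a rational pattern $H_1,\dots,H_m$, and a hyperbolic ball $B_1\Subset B$ meeting each $H_i\cap H_j$. There are a projective manifold $X$ uniformized by a bounded domain $\Omega$, and maps $E(B_1)\to\Omega\to E(B)$ whose composition is the inclusion.
\end{proposition}

\begin{proof}
Let $\mathcal O$ be the ring of integers of $\Q(\sqrt2,\sqrt{-1})$. The conjugate of $\rho$ under $\sqrt2\mapsto-\sqrt2$ is definite. So $\rho$ is anisotropic, and $U(\rho,\mathcal O)$ is a cocompact arithmetic lattice of simple type. Let $\Gamma$ be its principal congruence subgroup of large level $l$, which acts freely on $B$. Let $\cH$ consist of all $\gamma H_i$, $\gamma\in\Gamma$. Take $R$ as in Theorem \ref{MT3}, and at least the radius of $B_1$.

Choose normals $\nu_i\in\mathcal O^{n+1}$ to the $H_i$. Suppose that $\gamma H_i$ and $\gamma'H_j$ meet a ball of radius $R$. Then $\langle\gamma\nu_i,\gamma'\nu_j\rangle-\langle\nu_i,\nu_j\rangle$ lies in $l\mathcal O$, and all its conjugates are bounded independently of $l$. So it vanishes for large $l$. If $i=j$, then $\gamma\nu_i-\gamma'\nu_i$ is isotropic, and hence zero. By Witt's theorem, $\cH$ is $R$-sparse. The only members meeting $B_1$ are $H_1,\dots,H_m$. The images $D_i$ of the $H_i$ in $\Gamma\backslash B$ are smooth totally geodesic divisors with normal crossings.

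Stover and Toledo \cite[Theorem 1.2 and \S5]{ST} proved the following. If $D$ is a smooth totally geodesic divisor in a smooth compact quotient of the ball by a congruence lattice of simple type, then on some finite unramified covering there is a double covering branched exactly along the preimage of $D$. Pass to a common unramified covering for $D_1,\dots,D_m$, and let $X$ be the fibre product of the $m$ double coverings. It is a connected projective manifold. Its universal covering $\Omega$ is the universal covering of $B$ branched along $\cH$, so it is a bounded domain by Theorem \ref{MT3}.

The affine equations of the $H_i$ have even divisors on the simply connected manifold $\Omega$. Their square roots define a map $\Omega\to E(B)$. Over $B_1$ this is an unramified covering of $E(B_1)$, which is simply connected by Lemma \ref{sc}. So it has a section there.
\end{proof}

\subsubsection*{Proof of Theorem \ref{MT1}}
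\begin{proof}
Take the pattern and the maps $\Sigma^2K\to E(B)\to\Sigma^2K$ given by Proposition \ref{model}. By compactness, the first map takes values in $E(B_1)$ for a sufficiently large ball $B_1$. By Proposition \ref{compact}, their composition factors through $\Omega$.
\end{proof}

\subsubsection*{Proof of Theorem \ref{MT2}}
\begin{proof}
1) Products of manifolds uniformized by bounded domains have the same property. So it suffices to treat one degree $j$ and one cyclic group $G$ of infinite or prime power order. For $j\ge3$, the Moore space $M(G,j)$ is the double suspension of a finite complex, and has $\pi_j=H_j=G$. So Theorem \ref{MT1} applies. For $j=2$, take the pattern of Proposition \ref{model} 2), and choose $B_1$ such that $E(B_1)$ carries a cycle generating $G$. By Proposition \ref{compact}, $H_2(\Omega,\Z)=\pi_2(X)$ maps onto $G$. If $G$ is finite, enlarge $B_1$ so that the appropriate multiple of this cycle bounds in $E(B_1)$. Then in both cases the surjection splits.

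2) Take $m=n=3k$, and a rational pattern whose Gram matrix is close to the matrix with diagonal entries $1$ and all other entries $-2/3$. Any two of its members meet in $B$, and no three do. The group $(\Z/2)^m$ acts on the manifold $X$ of Proposition \ref{compact}. An element with a fixed point has at most two nonzero coordinates. Let $F\cong(\Z/2)^k$ be generated by $k$ elements with disjoint supports of size three. Then $F$ acts freely, and $X/F$ is a projective manifold uniformized by $\Omega$.

In the deck group of $\Omega\to B$, the stabilizer of a component $E(B_1)$ of the preimage of $B_1$ is the Kummer group $(\Z/2)^m$. It induces the above action on $X$. Hence $F$ lifts to a group of deck transformations of $\Omega\to X/F$, that is, to a subgroup of $\pi_1(X/F)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBCG} A. Bahri, M. Bendersky, F. R. Cohen and S. Gitler, The polyhedral product functor: a method of decomposition for moment-angle complexes, arrangements and related spaces, \emph{Adv. Math.} 225 (2010).

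\bibitem{Dav} M. W. Davis, The homology of a space on which a reflection group acts, \emph{Duke Math. J.} 55 (1987).

\bibitem{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem{DFW} K. Diederich, J. E. Forn{\ae}ss and E. F. Wold, Exposing points on the boundary of a strictly pseudoconvex or a locally convexifiable domain of finite 1-type, \emph{J. Geom. Anal.} 24 (2014).

\bibitem{For} F. Forstneri\v{c}, Noncritical holomorphic functions on Stein manifolds, \emph{Acta Math.} 191 (2003).

\bibitem{Fra} S. Frankel, Complex geometry of convex domains that cover varieties, \emph{Acta Math.} 163 (1989).

\bibitem{Gri} P. A. Griffiths, Complex-analytic properties of certain Zariski open sets on algebraic varieties, \emph{Ann. of Math.} 94 (1971).

\bibitem{GT} M. Gromov and W. Thurston, Pinching constants for hyperbolic manifolds, \emph{Invent. Math.} 89 (1987).

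\bibitem{Hir} F. Hirzebruch, Arrangements of lines and algebraic surfaces, in \emph{Arithmetic and geometry, Vol. II}, Birkh\"auser, 1983.

\bibitem{KP} J. Koll\'ar and J. Pardon, Algebraic varieties with semialgebraic universal cover, \emph{J. Topol.} 5 (2012); arXiv:1104.2309.

\bibitem{MS} G. D. Mostow and Y.-T. Siu, A compact K\"ahler surface of negative curvature not covered by the ball, \emph{Ann. of Math.} 112 (1980).

\bibitem{OAI} OpenAI, Symmetry of semialgebraic bounded domains with compact quotient, preprint, 2026, github.com/openai/math.

\bibitem{ST} M. Stover and D. Toledo, Residual finiteness for central extensions of lattices in $\mathrm{PU}(n,1)$ and negatively curved projective varieties, arXiv:2108.12404.

\bibitem{Won} B. Wong, Characterization of the unit ball in $\C^n$ by its automorphism group, \emph{Invent. Math.} 41 (1977).

\bibitem{Zha} S. Zhao, Birational Kleinian groups, arXiv:2103.09350.

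\bibitem{Zim} A. Zimmer, Smoothly bounded domains covering compact manifolds, arXiv:1910.05288.

\end{thebibliography}

\end{document}
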